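# Cartan rigidity for mapping class groups and relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an infinite mapping class group of an orientable surface of finite type, or a non-elementary relatively hyperbolic group with arbitrary peripheral subgroups. We prove that for every free ergodic probability measure preserving (pmp) action, the factor $L^\infty(X)\rtimes\Gamma$ is prime and has a unique Cartan subalgebra up to unitary conjugacy. This settles a conjecture of Chifan, Ioana and Kida on relatively hyperbolic groups. With Kida's orbit equivalence theorem, it also shows that all free ergodic pmp actions of non-exceptional mapping class groups are W\*-superrigid, in every genus. The proof uses neither weak amenability nor exactness.

## 1. Introduction

A countable group Γ is *Cartan-rigid* if, for every free ergodic pmp action $\Gamma\curvearrowright X$, every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.

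### Previous results

* Building on Ozawa–Popa [OP], Popa and Vaes proved that non-elementary free and hyperbolic groups are Cartan-rigid [PV1, PV2]. They use weak amenability. Ioana treated many amalgamated free products [Io].
* Chifan, Ioana and Kida [CIK] proved Cartan rigidity for groups hyperbolic relative to finitely generated, *residually finite* subgroups, and conjectured it for arbitrary peripheral subgroups. They also proved W\*-superrigidity for all actions of central quotients of braid groups on at least four strands. Their method reaches mapping class groups of *genus at most 2*.
* Chifan, Kida and Pant [CKP] proved primeness for mapping class groups of genus at most 2, and conjectured it for acylindrically hyperbolic groups. Chifan, Toyosawa and Yang [CTY] recently proved primeness for finitely generated relatively hyperbolic groups with *exact* peripheral subgroups, and uniqueness of Cartan subalgebras for certain relatively hyperbolic groups.
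* Proper proximality [BIP] holds for mapping class groups [HHL] and for all acylindrically hyperbolic groups [OTY]. It controls only *weakly compact* Cartan subalgebras.

### New results

Let $\mathscr C$ be the class of countable groups Γ of one of the following kinds.

* Γ is a subgroup of $\mathrm{Mod}(\Sigma)$ containing two independent pseudo-Anosov elements, where Σ is connected and orientable, of genus $g$ with $p$ punctures, and $3g+p\ge5$.
* Γ is not virtually cyclic and is hyperbolic relative to a finite family of proper subgroups.

The remaining infinite mapping class groups are virtually free, so they are of the second kind. We write $\prec$ for Popa's intertwining relation [Po2]. A subalgebra is *regular* if its normalizer generates the ambient algebra.

**Theorem A.** *Let $\Gamma\in\mathscr C$ act on a tracial von Neumann algebra $(B,\tau)$ with separable predual, preserving τ. Let $P\subset M=B\rtimes\Gamma$ be a regular von Neumann subalgebra with $P\not\prec_M B$. Then $P$ is not amenable relative to $B$, and $P'\cap M\prec_M B$.*

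**Corollary B.** *Every $\Gamma\in\mathscr C$ is Cartan-rigid, and $L(\Gamma)$ has no Cartan subalgebra. The factor $L^\infty(X)\rtimes\Gamma$ is prime for every free ergodic pmp action. If Γ is icc, then $L(\Gamma)$ is prime.*

*Proof.* A Cartan subalgebra $A$ equals its relative commutant, so Theorem A forces $A\prec_M B$. For $B=L^\infty(X)$ this gives unitary conjugacy by [Po1, Theorem A.1]. For $B=\mathbb C$ it contradicts the fact that $A$ is diffuse. In a tensor product of two II₁ factors, both factors are regular and neither intertwines into an abelian algebra. This gives primeness. ∎

**Corollary C.** *Let Γ have finite index in $\mathrm{Mod}(\Sigma)$, with $3g+p\ge5$. Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be free ergodic pmp actions, where Λ is any countable group. If $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$, then the actions are virtually conjugate.*

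*Proof.* By Corollary B the actions are orbit equivalent. By [Ki, Theorem 1.1] they are then virtually conjugate. ∎

### Method

We start from an idea of Chifan, Das and Sun [CDS, Theorem 4.1]. For acylindrically hyperbolic Γ, they show that two commuting subalgebras of $L(\Gamma)$ *normalized by Γ* cannot both be diffuse. Their argument has three steps. Regularity and malnormality give unitaries whose Fourier series avoid a small part of the group. These are truncated with control of the operator norm. The geometry of polygons then turns a commutation relation into an orthogonality relation.

We carry out these steps for subalgebras that are only regular. The small parts are now balls in a hyperbolic graph. The normalizer need not contain any group element, so we apply the last step to a central vector. It shows that all $P$-central states on a boundary algebra are uniformly non-singular with respect to one fixed state (Proposition 5.2). Averaging over the normalizer then produces an invariant state on the boundary, which cannot exist.

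The truncations require a finiteness property of the graph, which we call tameness. We verify it for coned-off Cayley graphs and curve graphs. We do not treat all acylindrically hyperbolic groups.

## 2. Tame graphs

The *Schur norm* $\|K\|_S$ of a kernel $K:I\times J\to\mathbb C$ is the infimum of $\sup_i\|\xi_i\|\sup_j\|\eta_j\|$ over Hilbert space factorizations $K(i,j)=\langle\xi_i,\eta_j\rangle$. It is submultiplicative for pointwise products. It does not increase under transposition or under pull-back along maps $I'\to I$, $J'\to J$. It bounds the norm of entrywise multiplication by $K$ on operator-valued matrices.

A subset of $I\times J$ is *elementary*, of complexity at most $n$, if it is a Boolean combination of $n$ sets of the form $\{(i,j):p(i)=q(j)\}$, where $p,q$ are arbitrary maps into a common set. Its indicator then has Schur norm at most $3^n$. Conditions on $i$ alone or on $j$ alone are elementary, and pull-backs of elementary sets are elementary.

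Let $V$ be the vertex set of a countable connected hyperbolic graph, and write
$$(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).$$
Fix an integer $\delta\ge1$ such that:

* $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $w,x,y,z$;
* geodesics $\gamma,\gamma'$ from $w$ to $x,y$ satisfy $d(\gamma(t),\gamma'(t))\le\delta$ for integers $0\le t\le(x|y)_w$.

In particular, geodesic quadrilaterals are $2\delta$-slim.

**Definition 2.1.** The graph $V$ is *tame* if it has the following two properties.

* **(C)** For each $r$ and each sufficiently large $\ell$ there is $N$ as follows. Whenever $d(a,b)=\ell$, there is a set $S(a,b)$ of at most $N$ vertices such that any $u,v$ with $d(u,a),d(v,b)\le r$ are joined by a geodesic meeting $S(a,b)$.
* **(E)** Every first-order formula $\phi(x_1,\dots,x_m;z_1,\dots,z_n)$ in the language of graphs defines an elementary subset of $V^m\times V^n$.

We use (E) only for formulas that prescribe finitely many distances, possibly after existential quantifiers.

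**Theorem 2.2.** *The conclusion of Theorem A holds for every countable group Γ with a non-elementary acylindrical action on a tame graph.*

We prove this in Sections 3–5. Sections 6 and 7 show that it applies to every group in $\mathscr C$.

For Sections 3–5, fix such an action and a vertex $o$. Write $|x|=d(o,x)$ and $|g|=|go|$. For each $x$, fix a geodesic $\gamma_x$ from $x$ to $o$. Apply (C) with $r=14\delta$ and some $\ell\ge4\delta$, and put $\theta=2^{-1/\ell}$. After discarding useless vertices, $S(a,b)$ lies within $\ell+3r$ of $a$. Sets of bounded size are always enumerated as tuples of a fixed length, with repetitions allowed. Rerouting a subsegment gives
$$d(u,v)=\min_{s\in S(a,b)}\big(d(u,s)+d(s,v)\big)\tag{2.1}$$
whenever some geodesic from $u$ to $v$ passes within $14\delta$ of both $a$ and $b$.

The group Γ has infinitely many independent loxodromic elements [Os, Theorem 1.1]. Taking powers gives:

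**(P)** For each $n$ there is $c_0$, and there are $s_1,\dots,s_n\in\Gamma$ with all $|s_i|$ arbitrarily large, such that the $2n$ points $s_i^{\pm1}o$ have pairwise Gromov products at most $c_0$ at $o$. The $2n$ sets $U_i^\pm=\{y:(y|s_i^{\pm1}o)_o>c_0+\delta\}$ are then pairwise disjoint.

## 3. Schur multiplier estimates

### 3.1. Radial kernels

For $k,l\in\{0,\frac12,1,\dots\}$ put
$$\Omega_{k,l}=\{(x,z)\in V^2:(o|z)_x=k,\ (o|x)_z=l\}.$$
These sets partition $V^2$, and $d=k+l$ on $\Omega_{k,l}$. The next lemma adapts Ozawa's argument for graphs of bounded degree [Oz].

**Lemma 3.1.** *The sets $\Omega_{k,l}$ are elementary of uniformly bounded complexity. Moreover $\sup_{0<\rho<1}\|\rho^{d}\|_S<\infty$.*

*Proof.* Put
$$\Omega'_{k,l}=\{(x,z):|x|-k=|z|-l\ge0,\ d(x,z)\le k+l\}.$$
A pair $(x,z)\in\Omega_{k_0,l_0}$ lies in $\Omega'_{k,l}$ exactly when $(k,l)=(k_0+e,l_0+e)$ with $0\le e\le(x|z)_o$. Hence $\Omega_{k,l}=\Omega'_{k,l}\setminus\Omega'_{k-1/2,l-1/2}$, where a set with a negative index is empty.

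For $k\le|x|$, let $A(x,k)$ consist of the vertices $\gamma_x(t)$ and the sets $S(\gamma_x(t),\gamma_x(t+\ell))$, whenever defined, for integers $t$ with $|t-k|\le\ell+\delta+2$. The size of $A(x,k)$ is uniformly bounded, and so is $|d(x,s)-k|$ for $s\in A(x,k)$.

Assume $|x|-k=|z|-l\ge0$. We claim that $d(x,z)\le k+l$ if and only if some $s\in A(x,k)$ and $s'\in A(z,l)$ satisfy
$$(d(x,s)-k)+d(s,s')+(d(s',z)-l)\le0.\tag{3.1}$$
One direction is the triangle inequality. For the other, take $k_0,l_0,e$ as above.

If $e\ge\delta+1$, choose $e'\in\{\delta,\delta+\frac12\}$ with $k-e'$ an integer. The points $s=\gamma_x(k-e')$ and $s'=\gamma_z(l-e')$ are within δ of each other, so they satisfy (3.1).

If $e<\delta+1$, take a geodesic σ from $x$ to $z$. When $k_0\ge\ell$, put $t=\lfloor k_0\rfloor-\ell$ and reroute $\sigma[t,t+\ell]$ through a point $s\in S(\gamma_x(t),\gamma_x(t+\ell))$. When $k_0<\ell$, take $s=x$. In both cases $s\in A(x,k)$. Do the same from the other end. The two rerouted segments do not overlap, so a geodesic passes through $s$ and then $s'$. This proves the claim.

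By the claim and (E), the set of pairs $((x,k),(z,l))$ with $(x,z)\in\Omega'_{k,l}$ is a single elementary set. This proves the first assertion. It also gives uniformly bounded vectors with
$$1_{\Omega'_{k,l}}(x,z)=\langle\xi(x,k),\eta(z,l)\rangle .$$
Tensor these with orthonormal basis vectors indexed by $|x|-k$ and $|z|-l$. The identity is unchanged, and now the $\xi(x,k)$ are orthogonal for fixed $x$, as are the $\eta(z,l)$ for fixed $z$. Summing a geometric series gives
$$\rho^{d(x,z)}=(1-\rho)\Big\langle\sum_k\rho^k\xi(x,k),\sum_l\rho^l\eta(z,l)\Big\rangle+\rho^{|x|+|z|+1}.$$
Since $\sum_k\rho^{2k}=(1-\rho)^{-1}$, the second assertion follows. ∎

### 3.2. Smoothing the Gromov product

We need a version of the Gromov product with exponentially small oscillation at infinity. The construction is a min-plus analogue of Mineyev's averaging [Mi].

Fix $x,x'\in V$. Put $D=d(x,x')$ and $t_j=D+(j+1)\ell$ for $j\ge-1$. *Band $j$* is the set $\{v:t_j\le d(x,v)<t_{j+1}\}$. Define $F=F_{x,x'}$ by $F(v)=(v|x')_x$ when $d(x,v)<t_1$. For $v$ in band $j+1$, with $j\ge0$, define
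$$F(v)=\min\big\{F(u)+2^{-j}(x|v)_u:\ d(x,u)=t_j,\ (x|v)_u\le3\delta\big\}.\tag{3.2}$$
Here $(x|v)_u=t_j-(u|v)_x$. The minimum exists because, inductively, $F$ takes finitely many values on each ball. The construction commutes with graph automorphisms.

**Lemma 3.2.** *We have $|F(v)-(v|x')_x|\le5\delta$ and $|F(v)-F(v')|\le C_D\,\theta^{(v|v')_x}$.*

*Proof.* We prove the following by induction on $j\ge0$:
$$v,v'\text{ in band }j,\quad (v|v')_x\ge t_{j-1}\quad\Longrightarrow\quad|F(v)-F(v')|\le2^{1-j}\delta.\tag{3.3}$$
For $j=0$ this follows from hyperbolicity, because $(v|x')_x$ and $(v'|x')_x$ are at most $t_{-1}$.

Let $v$ lie in band $j+1$. Any two competitors $u,u'$ in (3.2) satisfy $(u|u')_x\ge t_j-4\delta\ge t_{j-1}$, so (3.3) applies to them. One competitor is the point $v_j$ at distance $t_j$ from $x$ on a geodesic $[x,v]$, and it has $(x|v)_{v_j}=0$. Hence
$$|F(v)-F(v_j)|\le2^{1-j}\delta,\tag{3.4}$$
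and a minimizer $u$ satisfies $(x|v)_u\le2\delta$. Suppose $v'$ is also in band $j+1$ and $(v|v')_x\ge t_j$. Then $(u|v')_x\ge(u|v)_x-\delta$. So $u$ is a competitor for $v'$, and $F(v')\le F(v)+2^{-j}\delta$. By symmetry, (3.3) holds for $j+1$.

Summing (3.4) gives $|F(v)-F(v_i)|\le2^{2-i}\delta$ whenever $d(x,v)\ge t_{i+1}$. For $i=0$ this gives the first assertion, since $|(v_0|x')_x-(v|x')_x|\le\delta$. If $(v|v')_x\ge t_{i+1}$, then $d(v_i,v_i')\le\delta$, so (3.3) applies to $v_i,v_i'$. Since $F$ is bounded, the second assertion follows. ∎

**Lemma 3.3.** *Let $\alpha_\nu:I\to[-\varepsilon,\varepsilon]$ and $\beta_\nu:J\to[-\varepsilon,\varepsilon]$ for $1\le\nu\le n$. Then the kernel $\min_\nu(\alpha_\nu(i)+\beta_\nu(j))$ has Schur norm at most $C_n\varepsilon$.*

*Proof.* Let $\Psi(t)=(1-\|t\|_\infty)_+$ on $\mathbb R^n$. The kernel equals $4\varepsilon\Psi(t)-2\varepsilon$, where $t_\nu=(2\varepsilon-\alpha_\nu(i)-\beta_\nu(j))/4\varepsilon$. By Fourier inversion it suffices to check the classical fact that $\widehat\Psi\in L^1$. We have
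$$\widehat\Psi(y)=\int_0^1\prod_\nu\frac{2\sin(sy_\nu)}{y_\nu}\,ds .$$
Expand the sines with $|y_\nu|>1$ into exponentials and integrate by parts once. With $w(t)=(1+|t|)^{-1}$ this gives
$$|\widehat\Psi(y)|\le C\prod_\nu w(y_\nu)\sum_{\pm}w(\pm y_1\pm\dots\pm y_n).$$
Each term has integral $w^{*(n+1)}(0)$. This is finite by Young's inequality, since $w\in L^{(n+1)/n}(\mathbb R)$. ∎

**Proposition 3.4.** *Fix $D$, and let $X=(x,x')$ range over the pairs of vertices at distance $D$. The kernel*
$$(X,z)\longmapsto1_{\Omega_{k,l}}(x,z)\,\big(F_X(z)-F_X(o)\big)$$
*has Schur norm at most $C\theta^k$, with $C$ independent of $k,l$.*

*Proof.* Fix $k,l$. In this proof, "bounded" means bounded independently of $k,l,X,z$. If $k+l<t_1$, then $F_X(z)$ is determined by bounded distances, and the claim follows from (E) and Lemma 3.1. So assume $t_n\le k+l<t_{n+1}$ with $n\ge1$. Let $(x,z)\in\Omega_{k,l}$, and let σ be a geodesic from $x$ to $z$.

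*Step 1: chains.* For any $i<n$, iterating (3.2) gives
$$F_X(z)=\min\Big(F_X(u_i)+\sum_{m=i}^{n-1}2^{-m}(x|u_{m+1})_{u_m}\Big).\tag{3.5}$$
The minimum is over *chains* $u_i,\dots,u_n$. These are sequences with $u_n=z$ such that $d(x,u_m)=t_m$ and $(x|u_{m+1})_{u_m}\le3\delta$ for $m<n$.

Downward induction gives $(u_m|z)_x\ge t_m-4\delta$, and hence $d(u_m,\sigma(t_m))\le9\delta$, for $m<n$. Define markers $p_m=\gamma_x(t_m)$ if $t_m\le k$, and $p_m=\gamma_z(k+l-t_m)$ otherwise. Then $d(p_m,\sigma(t_m))\le\delta$. Call a sequence *guided* if $u_n=z$ and $d(u_m,p_m)\le10\delta$ for $m<n$. Every chain is guided.

*Step 2: two cuts.* Call $m\in\{0,\dots,n\}$ *left* if $t_{m+1}\le k$. Call it *right* if $m\ge1$ and $t_{m-1}\ge k$. The other indices, of which there are one or two, are *middle*.

If left indices exist, let $i$ be the largest and put $S=S(\gamma_x(t_i),\gamma_x(t_{i+1}))$. Otherwise put $i=0$ and $S=(x,x')$. We use (3.5) with this $i$. If right indices exist, let $j$ be the smallest and put
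$$S'=S\big(\gamma_z(k+l-t_{j-1}),\gamma_z(k+l-t_j)\big).$$
Otherwise put $S'=(z)$. Thus $S$ depends only on $X$, and $S'$ only on $z$.

Each point of a guided sequence is within $11\delta$ of the corresponding point of σ. Slim quadrilaterals and (2.1) therefore give the following, for every guided sequence.

* If $i$ is left, the distances from $x$ and $u_i$ to the middle points are computed through $S$.
* If $j$ exists, the distances from $x$ and $u_{j-1}$ to the right points are computed through $S'$.

*Step 3: profiles.* The *profile* of a guided sequence records:

* the distances from $u_i$ to the entries of $S$, if $i$ is left;
* the distances from the middle points to each other and to the entries of $S$ and $S'$;
* the distances from $u_j$ to the entries of $S'$, if $j$ exists.

All these points lie within bounded distance of $\gamma_x(\lfloor k\rfloor)$. So the profiles range over a fixed set of bounded size.

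Partition the pairs $(X,z)$ with $(x,z)\in\Omega_{k,l}$ according to two kinds of data. The first is the list of numbers $d(x,s)$, for $s$ in $S$ and in $S'$. The second is the set of profiles whose middle part is realized by some guided choice of middle points.

There are boundedly many pieces, each elementary of bounded complexity. Indeed, for $s\in S$ the number $d(x,s)-k$ is bounded and depends only on $X$. For $s\in S'$ the pair $(x,s)$ lies in some $\Omega_{k',l'}$ with $|k'-k|$ and $l'$ bounded, so Lemma 3.1 applies. Finally, realizability is expressed by one of finitely many first-order formulas. Their arguments are $S$, $S'$, $z$ and the middle markers, each of which is a function of $X$ alone or of $z$ alone. So (E) applies.

*Step 4: separation of variables.* Fix a piece and a profile ν. By Step 2, the left point, the middle points and the right points of a chain with profile ν can be chosen independently of each other.

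* If $i$ is left, the constraints on $u_i$ involve only $X$. Let $\alpha_\nu(X)$ be the least value of $F_X(u_i)-F_X(o)$ under these constraints. If there are no left indices, put $\alpha_\nu(X)=-F_X(o)$.
* The piece and ν determine whether middle points exist and satisfy the chain conditions. They also determine the costs of all steps involving a middle point, and the value $F_X(u_0)=(u_0|x')_x$ when $0$ is middle.
* The constraints and costs among right points involve only $z$. This is because $d(x,u_m)=\min_{s\in S'}(d(x,s)+d(s,u_m))$, and the numbers $d(x,s)$ are constant on the piece.

Let $\beta_\nu(z)$ be the least total of the middle and right costs. Empty minima are $+\infty$. On the piece,
$$F_X(z)-F_X(o)=\min_\nu\big(\alpha_\nu(X)+\beta_\nu(z)\big).$$
All finite values of $\alpha_\nu$ and $\beta_\nu$ have modulus at most $C\theta^k$. If there are no left indices, this holds because $k$ is bounded. Otherwise $t_i>k-2\ell$. For $\alpha_\nu$ use Lemma 3.2 and $(u_i|o)_x\ge t_i-10\delta$. For $\beta_\nu$ sum the weights $2^{-m}$ over $m\ge i$.

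Replacing $+\infty$ by $3C\theta^k$ does not change the minimum on the piece. Apply Lemma 3.3 and sum over the pieces. ∎

### 3.3. The boundary algebra

Pull the sets $\Omega_{k,l}$ back to $\Gamma\times\Gamma$ by the orbit map. For $f\in\ell^\infty(\Gamma)$ and $X,Z\in\Gamma$, put
$$\Delta_f(X,Z)=f(X^{-1})-f(X^{-1}Z).$$
Let $\mathcal D$ be the set of $f$ with $\sup_{k,l}\theta^{-k}\|1_{\Omega_{k,l}}\Delta_f\|_S<\infty$.

**Lemma 3.5.** *The set $\mathcal D$ is a unital $*$-algebra, invariant under left translation. Its norm closure has no Γ-invariant state. For $f\in\mathcal D$ and $t\in\Gamma$, we have $f(gt)-f(g)\to0$ as $|g|\to\infty$.*

*Proof.* Closure under products follows from
$$\Delta_{fh}=f(X^{-1})\Delta_h+h(X^{-1})\Delta_f-\Delta_f\Delta_h .$$
Translating $f$ by $s$ replaces $\Delta_f(X,Z)$ by $\Delta_f(Xs,Z)$. This changes the indices $k,l$ by at most $|s|$, so Lemma 3.1 gives invariance. Also $f(gt)-f(g)=\Delta_f((gt)^{-1},t^{-1})$, and the index $k$ of this pair tends to infinity with $|g|$.

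For $s\in\Gamma$ put $f_s(g)=F_{o,so}(go)$. Since $f_s(X^{-1}Z)=F_{Xo,Xso}(Zo)$, Proposition 3.4 gives $f_s\in\mathcal D$. By Lemma 3.2,
$$f_s(g)+f_{s^{-1}}(s^{-1}g)\ge|s|-10\delta .$$
Take $s_1,s_2$ as in (P), and put $f=\sum_{i=1}^2(f_{s_i}+f_{s_i^{-1}})/|s_i|$. As the $|s_i|$ tend to infinity, an invariant state would give $f$ a value at least $2-o(1)$. But $f\le1+o(1)$ uniformly, by Lemma 3.2 and the disjointness of the sets $U_i^\pm$. ∎

## 4. Regular subalgebras escape to infinity

Let $M=B\rtimes\Gamma$, and let $M_{\rm alg}$ be the linear span of the sets $Bu_g$. A function $f\in\ell^\infty(\Gamma)$ acts on $L^2(M)$ by $bu_g\mapsto f(g)bu_g$. This operator commutes with left and right multiplication by $B$. If the kernel $f(X^{-1}Z)$ has finite Schur norm, the operator maps $M$ to $M$ with norm at most that Schur norm.

Let $\Pi_R$ be the projection given by the indicator of $\{g:|g|\le R\}$. By (E) there is $C_R$ such that
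$$\|\Pi_R(x)\|\le C_R\|x\|\qquad(x\in M).$$
A bounded sequence $\xi_n\in L^2(M)$ *escapes* if $\|\Pi_R\xi_n\|_2\to0$ for every $R$. Escape is preserved by adjoints, by $\ell^\infty(\Gamma)$, and by multiplication by elements of $M_{\rm alg}$. For sequences bounded in operator norm, it is also preserved by multiplication by elements of $M$.

**Lemma 4.1.** *Every group $\mathcal G\subset\mathcal U(M)$ that generates $M$ contains an escaping sequence.*

*Proof.* We may assume that $\mathcal G$ is countable. Suppose that $\|\Pi_Rv\|_2\ge\varepsilon>0$ for some $R$ and all $v\in\mathcal G$.

We begin with a Powers-type estimate. Take $s_1,\dots,s_n$ as in (P), with $|s_i|>R+2c_0+2\delta$. If $y\notin U_i^-$, then
$$(s_iy|s_io)_o=|s_i|-(y|s_i^{-1}o)_o>R+c_0+\delta,$$
so the $R$-ball about $s_iy$ lies in $U_i^+$. Let $e_i^\pm$ be the projection given by the set $\{g:go\in U_i^\pm\}$.

For unitaries $v,w\in M$ put $y_i=\Pi_R(vu_{s_i}w)$. The operator $\xi\mapsto u_{s_i}\xi y_i^*$ has norm at most $C_R$, and it maps the kernel of $e_i^-$ into the range of $e_i^+$. Hence
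$$\|y_i\|_2^2=\langle u_{s_i}wy_i^*,v^*\rangle\le C_R\big(\|e_i^-(w)\|_2+\|e_i^+(v^*)\|_2\big).$$
The projections $e_i^\pm$ are mutually orthogonal, so $\sum_i\|y_i\|_2^2\le2C_R\sqrt n$.

Let $\mathcal K$ be the weak\* closed convex hull of the operators $\xi\mapsto v^*\Pi_R(v\xi w)w^*$, for $v,w\in\mathcal G$. Every $T\in\mathcal K$ satisfies
$$\langle T(1),1\rangle\ge\varepsilon^2,\qquad\sum_i\langle T(u_{s_i}),u_{s_i}\rangle\le2C_R\sqrt n.\tag{4.1}$$

We now use a double ergodicity argument, as in [Ka, DP]. Let μ be a fully supported probability measure on $\mathcal G$. By the Markov–Kakutani theorem, some $T\in\mathcal K$ satisfies
$$T(\xi)=\sum_s\mu(s)T(\xi s)s^*=\sum_s\mu(s)s^*T(s\xi).$$
Then $\zeta(v)=T(v)v^*$, for $v\in\mathcal G$, satisfies
$$\zeta(v)=\sum_s\mu(s)\zeta(vs)=\sum_s\mu(s)s^*\zeta(sv)s .$$
Put $q(v)=\sum_s\mu(s)\|\zeta(vs)-\zeta(v)\|_2^2$ and $q_m=\int q\,d\mu^{*m}$. The first identity gives
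$$q_m=\int\|\zeta\|_2^2\,d\mu^{*(m+1)}-\int\|\zeta\|_2^2\,d\mu^{*m},$$
so $\sum_mq_m\le1$. The second gives $q(v)\le\sum_s\mu(s)q(sv)$, so $q_m$ is nondecreasing. Thus $q_0=0$ and ζ is constant.

By density, $T(x)=\zeta(1)x$ for all $x\in M$. In particular $\langle T(u_s),u_s\rangle=\langle T(1),1\rangle$ for all $s\in\Gamma$. This contradicts (4.1) for large $n$. ∎

**Proposition 4.2.** *If $P\subset M$ is regular and $P\not\prec_MB$, then $\mathcal U(P)$ contains an escaping sequence.*

*Proof.* Suppose that $\|\Pi_Ra\|_2\ge\varepsilon>0$ for all $a\in\mathcal U(P)$. By Popa's criterion [Po2] there are $a_m\in\mathcal U(P)$ with $\|E_B(xa_my)\|_2\to0$ for all $x,y\in M$.

By acylindricity there is $R'$ such that, for $|g|>R'$ and every $g'\in\Gamma$, the set
$$\{s\in\Gamma:|s|\le R,\ |gsg'^{-1}|\le R\}\tag{4.2}$$
is finite. Indeed, for $s,s_0$ in this set, $ss_0^{-1}$ moves both $o$ and $g^{-1}o$ by at most $2R$.

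Fix $n$ and $\eta>0$. By Lemma 4.1, choose successively $v_1,\dots,v_n$ in the normalizer of $P$ with $\|\Pi_{R'}(v_jv_i^*)\|_2<\eta$ for $i<j$. Put
$$y_{i,m}=\Pi_R(v_ia_mv_i^*),\qquad\zeta_{i,m}=v_i^*y_{i,m}v_i .$$
Then $\|y_{i,m}\|\le C_R$, $\|\zeta_{i,m}\|_2\le1$ and $\langle\zeta_{i,m},a_m\rangle\ge\varepsilon^2$. Each Fourier coefficient of $y_{i,m}$ tends to zero in $\|\cdot\|_2$ as $m\to\infty$.

For $i<j$ and $w=v_jv_i^*$ we have $\langle\zeta_{i,m},\zeta_{j,m}\rangle=\langle wy_{i,m},y_{j,m}w\rangle$. Choose a finite Fourier truncation $w_0$ of $w$, supported on $\{|g|>R'\}$, with $\|w-w_0\|_2<\eta$. Replacing $w$ by $w_0$ changes the inner product by at most $2C_R^2\eta$. By (4.2), only a fixed finite set of Fourier coefficients of $y_{i,m}$ contributes to $\langle w_0y_{i,m},y_{j,m}w_0\rangle$. So this last quantity tends to zero. Therefore
$$n^2\varepsilon^4\le\limsup_m\Big\|\sum_i\zeta_{i,m}\Big\|_2^2\le n+2n^2C_R^2\eta .$$
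This is false for large $n$ and small η. ∎

## 5. Central states and the proof of Theorem 2.2

Let $\mathcal B_0$ be the linear span of the operators $yf$ on $L^2(M)$, for $y\in M_{\rm alg}$ and $f\in\mathcal D$. By Lemma 3.5 it is a $*$-algebra. Let $\mathcal B\subset\langle M,e_B\rangle$ be its norm closure.

We write $T\cdot\xi$ for the action of an operator $T$ on a vector $\xi\in L^2(M)$, and reserve juxtaposition for products. For $T\in\mathcal B_0$ and $x\in M_{\rm alg}$, both $T\cdot x$ and
$$x\cdot T:=(T^*\cdot x^*)^*$$
lie in $M_{\rm alg}$. For example, $(bu_g)\cdot h=h(g^{-1})bu_g$ for $h\in\mathcal D$. The last assertion of Lemma 3.5 implies
$$\|T\cdot(\xi_ny)-(T\cdot\xi_n)y\|_2\to0\tag{5.1}$$
for $T\in\mathcal B$, $y\in M_{\rm alg}$ and every escaping sequence $\xi_n$.

### 5.1. An approximate identity from thin triangles

For $f,h\in\mathcal D$ and $x\in M_{\rm alg}$, define the operator
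$$\mathcal E_{f,h}(x)=fxh-(f\cdot x)h-f(x\cdot h)+f\cdot(x\cdot h)\in\mathcal B_0 .$$
For cylinder functions on a free group it vanishes on long words. That fact is closely related to the Cotlar identity of Mei and Ricard [MR]. Let $m_\rho$ be the Fourier multiplier with symbol $\rho^{|g|}$.

**Lemma 5.1.** *For $y\in M_{\rm alg}$ we have $\|\mathcal E_{f,h}(y-m_\rho y)\|\le\varepsilon_{f,h}(\rho)\|y\|$, where $\varepsilon_{f,h}(\rho)\to0$ as $\rho\to1$.*

*Proof.* We have $\mathcal E_{f,h}(bu_g)=b\,(f-f(g))\,u_g\,(h-h(g^{-1}))$. Write operators as matrices with respect to $L^2(M)=\bigoplus_tu_tL^2(B)$. Then $\mathcal E_{f,h}$ multiplies the $(gt,t)$ entry by
$$(f(gt)-f(g))(h(t)-h(g^{-1}))=\Delta_f(X,Z)\Delta_h(Z,X),$$
where $X=(gt)^{-1}$ and $Z=t^{-1}$. On $\Omega_{k,l}$ this kernel has Schur norm at most $C\theta^{k+l}$, and $|g|=k+l$. So we can take
$$\varepsilon_{f,h}(\rho)=C\sum_{k,l}\theta^{k+l}(1-\rho^{k+l}).\qquad∎$$

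### 5.2. Central vectors

We pass to the bidual, as in [BC, BIP]. Let $M_0\subset\mathcal B$ be the norm closure of $M_{\rm alg}$. Let $p\in M_0^{**}\subset\mathcal B^{**}$ be the support of τ. It is central in $M_0^{**}$, and there is a normal isomorphism $\iota:M\to pM_0^{**}$ with $\iota(x)=px$ for $x\in M_0$.

Let $\mathcal H$ be the standard form of $\mathcal B^{**}$ [Ta, Chapter IX]. Each state φ on $\mathcal B$ is represented by a unique vector $\xi_\varphi$ in the positive cone. The Powers–Størmer inequality says that
$$\|\xi_\varphi-\xi_\psi\|^2\le\|\varphi-\psi\|.$$
For a von Neumann subalgebra $P\subset M$, let $\mathcal Z_P$ be the set of unit vectors ξ in the positive cone such that
$$\xi=p\xi p,\qquad\langle\iota(x)\xi,\xi\rangle=\tau(x)\ \ (x\in M),\qquad\iota(a)\xi=\xi\iota(a)\ \ (a\in P).$$

**Proposition 5.2.** *Suppose that $\mathcal U(P)$ contains an escaping sequence. Then there are a state ψ on $\mathcal B$ and $c>0$ such that $\langle\xi,\xi_\psi\rangle\ge c$ for all $\xi\in\mathcal Z_P$.*

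*Proof.* Let $a_n\in\mathcal U(P)$ escape. Along a free ultrafilter ω, put
$$\psi_+(T)=\lim_\omega\langle T\cdot a_n,a_n\rangle,\qquad\psi_-(T)=\lim_\omega\langle T\cdot a_n^*,a_n^*\rangle,\qquad\psi=\tfrac12(\psi_++\psi_-).$$
By Kaplansky's theorem, choose contractions $y_n\in M_{\rm alg}$ with $\|y_n-a_n\|_2\to0$. Fix $\rho<1$ and put $x_n=y_n-m_\rho y_n$. Since $y_n$ escapes, $\|x_n-a_n\|_2\to0$. By Lemma 3.1, $\|x_n\|\le\kappa$ for a constant κ *independent of ρ*.

Fix $\xi\in\mathcal Z_P$ and a self-adjoint contraction $T=\sum_iw_if_i\in\mathcal B_0$, where $w_i\in M_{\rm alg}$ and $f_i\in\mathcal D$. We estimate
$$I_n=\langle Tx_nT\xi,\iota(a_n)\xi\rangle$$
in two ways.

First we use the commutation relation $\iota(a_n)\xi=\xi\iota(a_n)$. It gives $\|(T-1)\iota(a_n)\xi\|\le\|(T-1)\xi\|$. Since $\langle x_n\xi,\iota(a_n)\xi\rangle=\tau(a_n^*x_n)\to1$, we obtain
$$\lim_\omega|I_n|\ge1-2\kappa\|(1-T)\xi\|.\tag{5.2}$$

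Second, write the right-hand copy of $T$ as $\sum_j\bar f_jw_j^*$. The definition of $\mathcal E$ gives
$$Tx_nT=(T\cdot x_n)T+T(x_n\cdot T)-z_n+\sum_{i,j}w_i\,\mathcal E_{f_i,\bar f_j}(x_n)\,w_j^*,$$
where $z_n=\sum_j\big(T\cdot(x_n\cdot\bar f_j)\big)w_j^*\in M_{\rm alg}$. Since ξ implements the trace on $\iota(M)$, the contributions of these four terms to $|I_n|$ are bounded as follows.

1. The first contributes at most $\|(T\cdot x_n)^*\iota(a_n)\xi\|=\|T\cdot x_n\|_2$.
2. The second contributes at most $\|(x_n\cdot T)\xi\|=\|T\cdot x_n^*\|_2$.
3. The third contributes at most $\|z_n\|_2$. By (5.1), $\|z_n-T\cdot(x_n\cdot T)\|_2\to0$. So $\|z_n\|_2\le\|T\cdot x_n^*\|_2+o(1)$.
4. By Lemma 5.1, the fourth tends to zero as $\rho\to1$, uniformly in $n$.

Combine these bounds with (5.2). Letting first $n\to\omega$ and then $\rho\to1$, we get
$$1\le2\kappa\|(1-T)\xi\|+\psi_+(T^2)^{1/2}+2\psi_-(T^2)^{1/2}.$$
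By density this holds for all self-adjoint contractions $T\in\mathcal B$.

Let φ be the state of ξ. For $0\le T\le1$ it follows that
$$\varphi(1-T)+\psi(T)\ge c:=(2\kappa+5)^{-2}.$$
Hence $\|\varphi-\psi\|\le2-2c$. The Powers–Størmer inequality gives $\langle\xi,\xi_\psi\rangle\ge c$. ∎

**Lemma 5.3.** *The set $\mathcal Z_P$ is nonempty if $P$ is amenable relative to $B$, or if $\mathcal U(P'\cap M)$ contains an escaping sequence.*

*Proof.* In both cases there is a state Φ on $\langle M,e_B\rangle$ with $\Phi|_M=\tau$ and
$$\Phi(aT)=\Phi(Ta)\qquad(a\in P,\ T\in\mathcal B).$$
In the first case this follows from the definition of relative amenability [OP].

In the second, let $b_n\in\mathcal U(P'\cap M)$ escape, and put $\Phi(T)=\lim_\omega\langle T\cdot b_n,b_n\rangle$. By (5.1),
$$\lim_\omega\langle T\cdot(b_ny),b_n\rangle=\lim_\omega\langle T\cdot b_n,b_ny^*\rangle$$
for $T\in\mathcal B$ and $y\in M_{\rm alg}$. Both sides are $\|\cdot\|_2$-continuous in $y$, so the identity holds for all $y\in M$. For $y=a\in P$ it reads $\Phi(Ta)=\Phi(aT)$.

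Let φ be the normal extension of $\Phi|_{\mathcal B}$ to $\mathcal B^{**}$. Then $\varphi(p)=1$ and $\varphi\circ\iota=\tau$. For $x\in M$ and $T\in\mathcal B$,
$$\varphi(\iota(x)T)=\Phi(xT),\qquad\varphi(T\iota(x))=\Phi(Tx).$$
Indeed, these identities hold for $x\in M_0$, and all four expressions are $\|\cdot\|_2$-continuous in $x$. So φ is $\iota(P)$-central. Uniqueness of the representing vector gives $\iota(a)\xi_\varphi\iota(a)^*=\xi_\varphi$ for $a\in\mathcal U(P)$. Thus $\xi_\varphi\in\mathcal Z_P$. ∎

**Proof of Theorem 2.2.** Let $P$ be regular with $P\not\prec_MB$, and suppose that the conclusion fails. The algebra $P'\cap M$ is also regular. So Proposition 4.2 and Lemma 5.3 show that $\mathcal Z_P\ne\emptyset$. By Propositions 4.2 and 5.2, the closed convex hull of $\mathcal Z_P$ does not contain $0$.

The normalizer of $P$ acts unitarily on $p\mathcal Hp$ by $\xi\mapsto\iota(v)\xi\iota(v)^*$, and it preserves $\mathcal Z_P$. It therefore fixes the vector $\zeta\ne0$ of least norm in that convex hull. Since $P$ is regular and ι is normal, $\iota(x)\zeta=\zeta\iota(x)$ for all $x\in M$. As $\zeta=p\zeta p$, we get $u_g\zeta=\zeta u_g$ for all $g\in\Gamma$.

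Thus $f\mapsto\langle f\zeta,\zeta\rangle/\|\zeta\|^2$ is a Γ-invariant state on the closure of $\mathcal D$. This contradicts Lemma 3.5. ∎

## 6. Relatively hyperbolic groups

A graph is *uniformly fine* if, for each $n$, the number of circuits of length at most $n$ through an edge is uniformly bounded. Here a circuit is an embedded cycle.

Let Γ be relatively hyperbolic as in the definition of $\mathscr C$. Let $V$ be its coned-off Cayley graph with respect to a finite relative generating set. This graph is equivariantly quasi-isometric to the relative Cayley graph. So it is hyperbolic, and the action is acylindrical and non-elementary [Os, Section 5].

The graph $V$ is uniformly fine. This standard fact is a form of the polygon inequality [DGO, Proposition 4.14] used in [CDS]. Indeed, a circuit visits each cone vertex at most once, so all its peripheral components are isolated. The inequality confines their labels to a finite set that depends only on the length of the circuit.

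**Proposition 6.1.** *Every uniformly fine hyperbolic graph is tame.*

*Proof of (C).* Let $d(a,b)=\ell\ge2r+3$. On a geodesic $[a,b]$ choose an edge $e=cc'$, with $c$ nearer to $a$, whose endpoints are more than $r$ from both $a$ and $b$. Let $S(a,b)$ consist of $c$, $c'$ and the vertices of all circuits through $e$ of length at most $2\ell+4r$.

Let $d(u,a),d(v,b)\le r$. The connected sets $Y=[u,a]\cup[a,c]$ and $Y'=[c',b]\cup[b,v]$ are disjoint. A geodesic $[u,v]$ has a subpath from $Y$ to $Y'$ whose interior avoids both. Either this subpath is $e$, or it closes up through $Y\cup e\cup Y'$ to one of the chosen circuits. In both cases it meets $S(a,b)$.

*Proof of (E).* We first show that for each $r$ there are sets $\mathcal L(x)$ of uniformly bounded size such that
$$\text{every path of length at most $r$ from $x$ to $z$ meets }\mathcal L(x)\cap\mathcal L(z).\tag{6.1}$$
Fix $o$ and the geodesics $\gamma_x$ as before, and put $n=r+\delta+1$. Let $\mathcal L(x)$ consist of the vertices of $\gamma_x$ within $n+r$ of $x$, together with all circuits of length at most $2n+3r+\delta$ that share an edge with this initial segment.

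Let β be a simple path of length at most $r$ from $x$ to $z$. If $|x|\ge n$, let $\gamma,\gamma'$ be the initial segments of $\gamma_x,\gamma_z$ ending at distance $|x|-n$ from $o$. Join their endpoints by a path of length at most δ. This path misses β. If $|x|<n$, let $\gamma,\gamma'$ be the whole geodesics. In both cases, call the resulting connected union $Y$.

If β meets $\gamma\cap\gamma'$, we are done. Otherwise a subpath of β runs from some $a\in\gamma\setminus\gamma'$ to some $b\in\gamma'\setminus\gamma$ with interior outside $Y$. A simple path in $Y$ from $a$ to $b$ starts with an edge of γ and ends with an edge of $\gamma'$. The two paths form a circuit contained in $\mathcal L(x)\cap\mathcal L(z)$. This proves (6.1).

We finish with a locality argument, as in [PST]. Let $\phi(\bar x;\bar z)$ have quantifier rank $q$, and take $r=2\cdot7^q+1$. Let $\bar s$ enumerate $\bigcup_i\mathcal L(x_i)\cap\bigcup_j\mathcal L(z_j)$. Partition the pairs $(\bar x,\bar z)$ according to all equalities among the variables and the entries of their lists. This is a finite elementary partition. On each piece, $\bar s$ is a function of $\bar x$ and also a function of $\bar z$. Any $z_j$ that occurs in $\bar s$ is then a function of $\bar x$, and we count it among the left variables.

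Delete all edges at $\bar s$, and add unary predicates marking each $s_i$ and its former set of neighbours. Then φ translates into a formula of the same quantifier rank in this new structure. By Gaifman's theorem [Li, Chapter 4], that formula is a Boolean combination of sentences and of formulas about the $7^q$-neighbourhood of the free variables.

By (6.1), this neighbourhood is the disjoint union of a part around the left variables and a part around the right variables, with no edges between them. A first-order property of a disjoint union is a Boolean combination of properties of the two parts. So on each piece, φ is a Boolean combination of conditions on $\bar x$ and conditions on $\bar z$. ∎

## 7. Curve graphs

Let $V$ be the curve graph of Σ, with $3g+p\ge5$, and let $G=\mathrm{Mod}(\Sigma)$. The graph is hyperbolic and pseudo-Anosov elements are loxodromic [MM1]. The action is acylindrical [Bo]. So the following proposition completes the proof of Theorem A.

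**Proposition 7.1.** *The curve graph is tame.*

Property (C) follows from Bowditch's theorem on tight geodesics [Bo, Theorem 1.2]; see also [We, Theorem 6.2]. It provides constants $k_0,k_1,N$ with the following property. Let $c$ lie on a tight geodesic from $a$ to $b$, at distance more than $r+k_1$ from both ends. Then the $k_0$-ball about $c$ meets every geodesic between the $r$-balls about $a$ and $b$, and at most $N$ of its vertices lie on tight geodesics between these balls. Any two vertices are joined by a tight geodesic [MM2], so these $N$ vertices serve as $S(a,b)$.

It remains to prove (E). Related stability properties of the curve graph were proved in [DKN]; we do not use them.

### 7.1. Subsurface projections

A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and Σ itself are included. The *level* of a domain is $0$ for an annulus. Otherwise it is $3g'+p'-3$, where $g'$ is the genus and $p'$ counts punctures and boundary components. Two distinct domains are disjoint, nested or overlapping, and proper nesting strictly lowers the level.

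A domain $W$ has a curve graph $\mathcal C(W)$ and a projection $\pi_W$. A curve *cuts* $W$ if its projection is nonempty. Let $G_W$ be the group of mapping classes supported in $W$. Fix a finite filling set μ of curves that meets every $G$-orbit of curves, and put $\pi_W(g)=\pi_W(g\mu)$ for $g\in G$. Write $d_W(\cdot,\cdot)$ for the diameter of the union of two projections.

We use the following standard facts, for a constant $E\ge1$ depending only on Σ and μ. For (M1)–(M5) see [MM2, Be] and [BHS, Section 11].

* **(M1)** Projections are equivariant. The sets $\pi_W(g)$ are nonempty. They, and the projections of multicurves, have diameter at most $E$. The group $G_W$ fixes every curve that does not cut $W$, and it has $E$-dense orbits in the unbounded connected graph $\mathcal C(W)$. If $U\ne W$ is disjoint from $W$ and has level at least that of $W$, then $d_U(g,hg)\le E$ for all $h\in G_W$.
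* **(M2)** (Behrstock's inequality.) If $U$ and $W$ overlap, then $\min\{d_U(g,\partial W),d_W(g,\partial U)\}\le E$.
* **(M3)** (Bounded geodesic image.) If $W\subsetneq U$ and $d_W(1,g)>E$, then $d_U(1,\partial W)\le d_U(1,g)+E$.
* **(M4)** (Large links.) For each $U$ and $g$ there are at most $E\,d_U(1,g)+E$ proper subdomains of $U$ such that every $W\subsetneq U$ with $d_W(1,g)>E$ is contained in one of them.
* **(M5)** For each $K$, only finitely many $g$ satisfy $d_U(1,g)\le K$ for all $U$.
* **(M6)** For each $r$, the graph $\mathcal C(W)$ has a cover of bounded multiplicity, by sets of bounded diameter, such that every set of diameter at most $r$ lies in a member. The bounds depend only on $r$ and Σ.

Fact (M6) holds because curve graphs have finite asymptotic dimension [BF]. In levels $0$ and $1$ they are quasi-trees.

### 7.2. Twisting and reduction

**Lemma 7.2.** *Let $\alpha_1,\dots,\alpha_t$ be curves and let $h_1,\dots,h_t\in G_W$. Suppose that, whenever $\alpha_i$ and $\alpha_j$ both cut $W$ and $h_i\ne h_j$,*
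$$d_W(\alpha_i,\alpha_j)>2^qE\qquad\text{and}\qquad d_W(h_i\alpha_i,h_j\alpha_j)>2^qE.$$
*Then the tuples $(\alpha_i)$ and $(h_i\alpha_i)$ satisfy the same formulas of quantifier rank at most $q$.*

*Proof.* Let $q=0$. If $h_i=h_j$, or if one of the two curves does not cut $W$, then the pair $(\alpha_i,\alpha_j)$ is moved by a single mapping class. Otherwise the two curves are distinct and non-adjacent both before and after the move, by (M1). So atomic formulas are preserved.

Assume the hypothesis for $q+1$, and let β be any curve. We find $h\in G_W$ such that adjoining $(\beta,h)$ gives the hypothesis for $q$.

* If β does not cut $W$, take $h=1$.
* If β cuts $W$ and $d_W(\beta,\alpha_i)\le2^qE$ for some $\alpha_i$ cutting $W$, take $h=h_i$ and use the triangle inequality.
* Otherwise, choose $h$ so that $\pi_W(h\beta)$ is more than $2^qE$ from all the sets $\pi_W(h_i\alpha_i)$.

The hypothesis is symmetric in the two tuples, so the usual back-and-forth induction applies. ∎

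For $K\ge2E$, let $G(j,n,K)$ be the set of $g\in G$ such that $d_U(1,g)\le K$ for all domains $U$ of level at least $j$, except for at most $n$ domains of level exactly $j$. We call those domains *exceptional* for $g$. We have three basic facts.

* $G=G(j,1,K)$ when $j$ is the level of Σ.
* $G(0,0,K)$ is finite, by (M5).
* For $j\ge1$ there is $n'$, depending only on $K$ and Σ, with
$$G(j,0,K)\subset G(j-1,n',K).\tag{7.1}$$

To see (7.1), apply (M4) to Σ, and then repeatedly to each resulting domain of level at least $j$. This produces boundedly many domains of level less than $j$. Every $W$ of level $j-1$ with $d_W(1,g)>K$ is contained in one of them, and hence equals it.

**Lemma 7.3.** *Let $W$ be exceptional for $g\in G(j,n,K)$. Let $h\in G_W$ satisfy $d_W(1,hg)\le K'$, where $K'\ge3K+2E$. Then $hg\in G(j,n-1,K')$.*

*Proof.* Let $U$ have level at least $j$, with $d_U(1,hg)>K'$. Then $U\ne W$. We assign to $U$, injectively, an exceptional domain of $g$ that differs from $W$ and has the same level as $U$.

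The case $U\supsetneq W$ cannot occur. In that case $hU=U$ and $d_U(1,g)\le K$, so (M3) would give
$$d_U(1,hg)\le d_U(1,\partial W)+d_U(\partial W,g)\le3K+2E.$$
If $U$ is disjoint from $W$, then $U$ is exceptional for $g$ by (M1), and we assign $U$ itself.

For every $Y$ overlapping $W$ we have
$$\min\{d_Y(1,\partial W),d_Y(\partial W,g)\}\le E.\tag{7.2}$$
Otherwise (M2) would give $d_W(1,g)\le2E\le K$. Now suppose that $U$ overlaps $W$. Then
$$K'<d_U(1,hg)\le d_U(1,\partial W)+d_{h^{-1}U}(\partial W,g).$$
If the first summand exceeds $K'/2$, assign $Y=U$. Otherwise the second does, and we assign $Y=h^{-1}U$. In both cases (7.2) gives $d_Y(1,g)>K'/2-E\ge K$. By (7.2) again, no $Y$ arises in both ways. So the assignment is injective. ∎

### 7.3. Proof of (E)

Fix a formula φ of quantifier rank $q$, with $t$ free variables divided into a left and a right group. Every curve has the form $g\alpha$ with $\alpha\in\mu$. So it suffices to fix $\alpha_1,\dots,\alpha_t\in\mu$ and show that
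$$\mathcal R=\{(g_1,\dots,g_t):\phi(g_1\alpha_1,\dots,g_t\alpha_t)\text{ holds}\}$$
is elementary. We prove the following statement.

> For all $j$, $n_1,\dots,n_t$ and $K\ge2E$, the restriction of $\mathcal R$ to $\prod_iG(j,n_i,K)$ is elementary.

We induct on $j$, and for fixed $j$ on $\sum n_i$, treating all $K$ at once. If $\sum n_i=0$, then either $j=0$ and the product is finite, or (7.1) applies.

So assume, after relabelling, that $n_1>0$. We partition the product finitely many times. Each condition used is either a condition on a single $g_i$, or an equality between a function of some $g_i$ and a function of some $g_{i'}$. All pieces are therefore elementary. The piece on which $g_1$ has no exceptional domain is covered by the induction hypothesis. Elsewhere, choose an exceptional domain $W=W(g_1)$.

*Step 1: locating $W$.* Enumerate the exceptional domains of each $g_i$. Partition according to whether, and in which position, $W$ occurs in each list. On a piece, the set $I$ of indices for which $W$ is exceptional is constant, and $1\in I$. Moreover, $W$ is a function of $g_i$ alone for each $i\in I$.

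*Step 2: clusters.* Put $r=(2^q+2)E$. For each domain fix an enumerated cover as in (M6) for this $r$. For $i\in I$, list the boundedly many members of the cover of $\mathcal C(W)$ that contain $\pi_W(g_i)$. Join $i,i'\in I$ if their lists share a member, and call the connected components *clusters*. Call a cluster *near* if it contains an index $i$ with $d_W(1,g_i)\le K+r$. Call it *far* otherwise.

After a further partition, the clusters and their types are constant. There is a constant $K_1$, independent of the tuple, with the following properties.

* We have $d_W(1,g_i)\le K_1$ whenever $i$ is not in a far cluster.
* For each cluster, the union of its projections has diameter at most $K_1$.
* If $i$ lies in a far cluster and $i'$ lies outside that cluster, then $d_W(g_i,g_{i'})>r$.

*Step 3: a common location for each far cluster.* Fix enumerated covers as in (M6) for $K_1$. For a far cluster $c$, let $Y_c$ be the first member that contains all its projections. Each $i\in c$ has a bounded list of members containing $\pi_W(g_i)$. The equalities between these lists determine the position of $Y_c$ in each of them. So, after a further partition, $Y_c$ is a function of $g_i$ alone for each $i\in c$.

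*Step 4: moving the far clusters.* Fix a constant $K_2$ much larger than $K_1$, $r$, $E$ and the diameter bound of these covers. By (M1), choose $h_c\in G_W$ that moves a point of $Y_c$ to distance $K_2\min c$ from $\pi_W(1)$, up to an error $E$. Here $\min c$ is the least index in $c$. Make this choice depend only on $W$, $Y_c$ and $c$.

Put $h_i=h_c$ for $i$ in a far cluster $c$, and $h_i=1$ for all other $i$. On each piece, $g_i'=h_ig_i$ is a function of $g_i$ alone.

If $h_i\ne h_{i'}$, then both $d_W(g_i,g_{i'})$ and $d_W(g_i',g_{i'}')$ exceed $r$. When $g_i\alpha_i$ cuts $W$, its projection lies in $\pi_W(g_i)$, which has diameter at most $E$. So Lemma 7.2 applies to the curves $g_i\alpha_i$ and gives
$$(g_1,\dots,g_t)\in\mathcal R\iff(g_1',\dots,g_t')\in\mathcal R.$$

All the numbers $d_W(1,g_i')$ are bounded by a constant $K'\ge3K+2E$. By Lemma 7.3, $g_i'\in G(j,n_i-1,K')$ for $i\in I$. For $i\notin I$ we have $g_i'=g_i\in G(j,n_i,K')$.

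Thus on each piece, $\mathcal R$ agrees with a coordinatewise pull-back of a relation that is elementary by the induction hypothesis. This proves (E), and with it Proposition 7.1 and Theorem A. ∎
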